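\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\Gamma\backslash G}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\Sm}{\mathsf S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Equipartition of Fourier coefficients]{Equipartition of Fourier coefficients of restrictions of Hecke--Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the restriction of a Hecke--Maass cusp form on the modular surface to a distance circle in a Fourier series. We prove that, in mean square over the centre, the energy of the coefficients follows the arcsine law in every non-glancing window of frequencies whose length tends to infinity, however slowly. There is no average over the form, and no form is excluded. The proof also shows that the fourth moment over the whole surface, cusp included, tends to its Gaussian value, and that the mass equidistributes in almost every ball much larger than a wavelength. All results are unconditional. The tools are an approximate conservation law for products of Fourier coefficients, amplification on unions of geodesic tubes, and a sieve bound that does not need the Ramanujan conjecture.
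\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $e_j$ be the Laplace eigenfunctions of a compact surface, with frequencies $\lambda_j$, and let $\psi_k$ be the Fourier basis of a closed curve $\Sigma$, with frequencies $\mu_k$. Wyman, Xi and Zelditch \cite{WXZ1} determined, in this setting and in higher dimensions, how the numbers $|\int_\Sigma e_j\overline\psi_k|^2$ are distributed after summation over $\lambda_j\le\lambda$. The ratio $c=\mu_k/\lambda_j$ follows the arcsine law, with density proportional to $(1-c^2)^{-1/2}$. The law persists in ladders $|\mu_k-c\lambda_j|\le w$ whose width $w$ grows slowly.

Behind their work lies a question about a single eigenfunction. In negative curvature its coefficients in the range $c<1$ should all be of about the same size. This expectation is recorded as unproved in \cite{WXZ1} and is called \emph{equipartition of energy} in \cite{WXZ2}. Both papers trace the problem to automorphic forms restricted to circles, geodesics and horocycles. Quantum ergodic restriction theorems \cite{TZ,DZ} treat windows of length comparable to $\lambda_j$, along a subsequence of density one. Restricted equidistribution for the full sequence of Hecke--Maass forms is the subject of conjectures of Young \cite{Yo} and of work under the generalized Lindel\"of hypothesis \cite{SZ}.

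Equipartition in short windows is a question about fourth moments. On a circle the zeroth coefficient is a multiple of the value at the centre, so the question is tied to the $L^4$-norm problem. The random wave conjecture \cite{HeR} predicts that a Hecke--Maass form with second moment $1$ has fourth moment tending to $3$. On the modular surface, Buttcane and Khan \cite{BK} proved this under the generalized Lindel\"of hypothesis. Under the same hypothesis Humphries \cite{Hu} proved equidistribution in almost every ball of radius $T^{-1+\epsilon}$, where $T$ is the spectral parameter. Humphries and Khan \cite{HK1} obtained both statements for dihedral forms, which do not occur at level one. For general forms the $L^4$ norm was bounded by $T^{3/152+\epsilon}$ in \cite{HK2} and by $T^\epsilon$ by Ki \cite{Ki}.

In this article we prove equipartition on circles with typical centre for every Hecke--Maass cusp form on the modular surface. We also solve the $L^4$-norm problem there.

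\subsection{Statement of Results}

Let $G=\mathrm{PSL}_2(\R)$, $\Gamma=\mathrm{PSL}_2(\Z)$ and $M=\Gamma\backslash\mathbb H$. We give $M$ and $\GG$ their invariant \emph{probability} measures and write $\|\cdot\|$ for the $L^2$ norm. Throughout, $u$ is a real Hecke--Maass cusp form with
\[
\Delta u=-(\tfrac14+T^2)u,\qquad \|u\|=1,
\]
and limits are taken along any sequence of such forms with $T\to\infty$.

Fix $r>0$. Let $\Sigma_z\subset\mathbb H$ be the circle of radius $r$ about $z$, and let $\ell=2\pi\sinh r$ be its length. Put
\[
\psi_k=\ell^{-1/2}e^{ik\theta},\qquad \mu_k=\frac{|k|}{\sinh r},\qquad \widehat u_z(k)=\int_{\Sigma_z}u\,\overline\psi_k\,ds .
\]

\begin{theorem}\label{ladder}
Fix $c\in(0,1)$, and let $w\to\infty$ with $w=o(T)$. Then
\[
\int_M\Bigg|\frac{T}{2w}\sum_{|\mu_k-cT|\le w}|\widehat u_z(k)|^2-\frac{2\ell}{\pi\sqrt{1-c^2}}\Bigg|^2dz\longrightarrow0 .
\]
Moreover $\int_M|\widehat u_z(k)|^4\,dz\ll T^{-2}$ uniformly for $\mu_k\le cT$.
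\end{theorem}

The first assertion is the ladder asymptotic of \cite{WXZ1} for one eigenfunction. The second shows that, for most centres, almost all of the energy in the window is carried by coefficients of size comparable to $T^{-1/2}$.

The coefficients contain a universal Legendre factor, which we now remove. Put
\[
X_1=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad X_2=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \Theta=\tfrac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
and let $R=X_1+iX_2$, $L=X_1-iX_2$ and $\Omega=\Theta^2-X_1^2-X_2^2$. A function $f$ on $\GG$ has weight $m$ if $\Theta f=imf$. The representation $\pi\subset L^2(\GG)$ generated by $u$ has an orthonormal basis $u_k$, where $u_k$ has weight $k$, $u_0=u$, and
\begin{equation}\label{ladderops}
Ru_k=c_ku_{k+1},\qquad Lu_{k+1}=-c_ku_k,\qquad c_k=\sqrt{T^2+(k+\tfrac12)^2}.
\end{equation}
We will see that $|\widehat u_z(k)|$ equals $|u_k(z)|$ times a factor independent of $z$.

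\begin{theorem}\label{variance}
Fix $A>0$ and real numbers $b_1,\dots,b_W$. Then
\[
\limsup_{T\to\infty}\ \sup_{|k|\le AT}\ \int_M\Big|\sum_{j=1}^Wb_j\big(|u_{k+j}|^2-1\big)\Big|^2dz\le2\sum_{j=1}^Wb_j^2 .
\]
\end{theorem}

The next theorem shows that the constant $2$ is sharp.

\begin{theorem}\label{fourth}
For every bounded continuous function $\phi$ on $M$,
\[
\int_M\phi\,u^4\,dz\longrightarrow3\int_M\phi\,dz .
\]
\end{theorem}

For $\phi=1$ and the measure $y^{-2}dx\,dy$, this is the asymptotic $\|u\|_4^4\sim\frac9\pi\|u\|_2^4$ of \cite{BK}. We also obtain equidistribution down to the wavelength.

\begin{corollary}\label{balls}
If $\rho\le1$ and $\rho T\to\infty$, then the mean of $u^2$ over the ball $B(z,\rho)\subset\mathbb H$ tends to $1$ in $L^2(M)$ as a function of $z$.
\end{corollary}

These results give no rate of convergence, since they use Lindenstrauss's theorem. They say nothing about a prescribed centre or about moments beyond the fourth.

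Everything is deduced from two theorems on the products
\[
p_{kl}=u_k\overline u_l .
\]
Let $\Pi_{>H}$ be the spectral projection of $L^2(\GG)$ onto $\{\Omega>\frac14+H^2\}$, and let $\Pi_{\le H}=1-\Pi_{>H}$. The first theorem contains all of the arithmetic.

\begin{theorem}\label{low}
Fix $A,K\ge1$ and $m\in\Z$. Uniformly for $|k|\le AT$,
\[
\big\|\Pi_{\le K\sqrt T}\,(p_{k+m,k}-\delta_{m,0})\big\|\longrightarrow0 .
\]
\end{theorem}

The second uses only \eqref{ladderops}. Fix a real function $\chi\in\R+C_c^\infty(M)$ and set
\[
J_{kl}=\re\langle\chi p_{kl},\chi p_{k+1,l+1}\rangle+\|\chi p_{k+1,l}\|^2 .
\]
Applying $\Pi_{\le H}$ or $\Pi_{>H}$ to each $\chi p$ in this formula gives a splitting $J_{kl}=J^{\le H}_{kl}+J^{>H}_{kl}$.

\begin{theorem}\label{conserved}
Let $\WW\subset[-AT,AT]$ consist of $W\le\min(H,\sqrt T)$ consecutive integers. Let $N$ be the maximum of $\|u_j\|_4^2$ over all $j$ within distance $3$ of $\WW$. For $k,l,k',l'\in\WW$,
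\begin{align}
J^{>H}_{kl}&=J^{>H}_{k'l'}+O\big(N^2(W^2/T+W/H)\big),\label{consJ}\\
\|\Pi_{>H}\chi p_{k+1,l-1}\|&=\|\Pi_{>H}\chi p_{kl}\|+O(NW/H).\label{consQ}
\end{align}
The constants depend only on $A$ and $\chi$.
\end{theorem}

Several ideas in the proofs come from earlier work. Recurrences for the $p_{kl}$ go back to Zelditch \cite{Ze}. Pairing four automorphic forms in two ways is the basis of \cite{BR} and of the bootstrap method of \cite{Ad}. The link between $L^4$ norms and mass in geodesic tubes is developed in \cite{Sog,BS}. Amplification \cite{IS} was applied to tubes and geodesics in \cite{BL,Ma,HH}, and Marshall \cite{Ma} showed how much more it yields when the Hecke eigenvalues are not often small. When they are often small we use a sieve, following Holowinsky \cite{Ho} and the method of \cite{Sh,NT}. The division into these two cases is modelled on \cite{HS}.

Section \ref{EXAMPLES} computes the Legendre factor and checks the constants in a Gaussian model. Section \ref{MAIN} derives the main results from Theorems \ref{low} and \ref{conserved}. Those two theorems are proved in Sections \ref{LOW} and \ref{CONSERVED}.

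\section{Examples}\label{EXAMPLES}

\subsection{Distance Circles}

Write $\mathbf k(\theta)=\exp(\theta\Theta)$. If $g$ lies over $z$, then $\theta\mapsto g\mathbf k(\theta)\exp(rX_1)$ parametrizes $\Sigma_z$, and
\[
u\big(g\mathbf k(\theta)\exp(rX_1)\big)=\sum_kP_k\,u_k(g)e^{ik\theta},\qquad P_k=\langle\pi(\exp rX_1)u_0,u_k\rangle .
\]
Hence
\begin{equation}\label{factor}
|\widehat u_z(k)|^2=\ell\,|P_k|^2|u_k(z)|^2 .
\end{equation}
In the circle model of the principal series,
\[
|P_k|=\Big|\frac1{2\pi}\int_0^{2\pi}\varrho^{-1/2+iT}e^{-ik\theta}d\theta\Big|,\qquad \varrho=\cosh r+\sinh r\cos\theta .
\]
Let $\nu=k/T$ stay in a compact subset of $(-\sinh r,\sinh r)$. The phase $\log\varrho-\nu\theta$ has two critical points $\theta_\pm$, where $(1+\nu^2)\varrho=\cosh r\pm(\sinh^2r-\nu^2)^{1/2}$. Its second derivative there is $\mp(\sinh^2r-\nu^2)^{1/2}/\varrho$. Stationary phase gives
\begin{equation}\label{legendre}
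|P_k|^2=\frac{1+\sin(T\Phi(k/T))+O(T^{-1})}{\pi\sqrt{T^2\sinh^2r-k^2}},
\end{equation}
where $\Phi$ is smooth and $\Phi'=\pm(\theta_+-\theta_-)\notin2\pi\Z$. In particular the sine has mean $o(1)$ on any interval of $k$ whose length tends to infinity.

\subsection{The Gaussian Model}

Replace the $u_k$ by independent standard complex Gaussians and take $\chi=1$. Then
\[
\|p_{kl}\|^2=1+\delta_{kl},\qquad J_{kl}=1+\delta_{kl}+\delta_{k+1,l}.
\]
The Kronecker deltas come from the constant components of the $p_{kk}$. Once these are removed, $J_{kl}$ is constant, as in Theorem \ref{conserved}. We will show that Hecke--Maass forms have the same limiting values of $J_{kl}$. In the model the integral in Theorem \ref{variance} equals $\sum b_j^2$. The extra factor $2$ allows for correlations such as $|u_{-k}|=|u_k|$, which holds because $u$ is real.

\section{Proofs of Theorems \ref{ladder}--\ref{fourth} and Corollary \ref{balls}}\label{MAIN}

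\subsection{Raising and Lowering}

We have $R^*=-L$. On functions of weight $m$,
\[
R^*R=\Omega+m(m+1),\qquad L^*L=\Omega+m(m-1).
\]
So in weight $m$ both operators have norm at most $H+|m|+1$ on the range of $\Pi_{\le H}$, and both are bounded below by $H$ on the range of $\Pi_{>H}$. The Leibniz rule gives
\begin{equation}\label{leibniz}
Rp_{kl}=c_kp_{k+1,l}-c_{l-1}p_{k,l-1},\qquad Lp_{k+1,l}=c_lp_{k+1,l+1}-c_kp_{kl}.
\end{equation}
Note that $|c_k-c_l|\le|k-l|$, and that $c_k\asymp T$ for $|k|\le AT$.

For an interval $\WW$ of $W$ integers, let $A_0$, $A_0'$ and $A_1$ be the averages over $j\in\WW$ of $p_{jj}$, $p_{j+1,j+1}$ and $p_{j+1,j}$. Regrouping the four factors in $J_{kl}$ gives
\begin{equation}\label{crossing}
J_{kk}=2\int\chi^2|u_k|^2|u_{k+1}|^2,\qquad \frac1{W^2}\sum_{k,l\in\WW}J_{kl}=\|\chi A_1\|^2+\langle\chi A_0',\chi A_0\rangle .
\end{equation}

\subsection{The Upper Bound}

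\begin{proposition}\label{upper}
Uniformly for $|k|\le AT$, we have $\|u_k\|_4\ll1$ and $J_{kk}\le2\|\chi\|^2+o(1)$.
\end{proposition}

\begin{proof}
Let $N=\max_{|j-k|\le2\sqrt T}\|u_j\|_4^2$, so that $N\ge1$. Fix a small $\epsilon>0$ and put $W=\lfloor\epsilon\sqrt T\rfloor$ and $H=\epsilon^{-2}\sqrt T$. Choose $\WW$ containing $k$.

By \eqref{leibniz} the sums $RA_0$ and $LA_1$ telescope, and they have norm $O(NT/W)$. Thus $\Pi_{>H}A_0$ and $\Pi_{>H}A_1$ have norm $O(\epsilon N)$. Theorem \ref{low} controls the low frequencies, and $\|A_0'-A_0\|\le2N/W$. So \eqref{crossing} gives
\[
\frac1{W^2}\sum_{i,j\in\WW}J_{ij}=\|\chi\|^2+O(\epsilon N^2)+o(N^2).
\]
For $i,j\in\WW$, \eqref{leibniz} gives $\|\Pi_{\le H}\chi(p_{i+1,j+1}-p_{ij})\|\ll NH/T$. Therefore $J^{\le H}_{ij}\ge-o(N^2)$, and \eqref{consJ} yields
\[
J_{kk}^{>H}\le\|\chi\|^2+O(\epsilon N^2)+o(N^2).
\]
In weights $0$ and $1$ we have $\|R\chi\Pi_{\le H}\|\ll H$, and hence $\|\Pi_{\le H}\chi\Pi_{>KH}\|\ll1/K$ for every $K\ge1$. Theorem \ref{low} therefore gives $J^{\le H}_{kk}=\|\chi\|^2+o(N^2)$. Since $\epsilon$ is arbitrary,
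\begin{equation}\label{upperN}
J_{kk}\le2\|\chi\|^2+o(N^2).
\end{equation}

It remains to bound $N$. Expanding $\int L(\chi^2u_{k+1}u_k\overline u_k^2)=0$ gives
\begin{equation}\label{parts}
\int\chi^2|u_k|^4=2\int\chi^2|u_k|^2|u_{k+1}|^2-\int\chi^2u_{k+1}u_{k-1}\overline u_k^2+O(N^2/T).
\end{equation}
Take $\chi=1$ and apply Cauchy--Schwarz and \eqref{upperN}. For large $T$ and $|k|\le2AT$ we get
\[
\|u_k\|_4^4\le3+\tfrac12\max_{|j-k|\le3\sqrt T}\|u_j\|_4^4 .
\]
Iterate this $\lceil\log^2T\rceil$ times and use the standard crude bound $\|u_j\|_\infty\le T^{O(1)}$. We obtain $\|u_k\|_4\ll1$ for $|k|\le AT$. As $A$ is arbitrary, $N\ll1$.
\end{proof}

\subsection{Proofs of Theorems \ref{variance} and \ref{fourth}}

Take $\chi=1$ and any sequence of pairs $(u,k_0)$ with $|k_0|\le AT$. Pass to a subsequence along which
\[
Q_{kl}=\lim\|p_{k_0+k,k_0+l}\|^2,\qquad \mathcal J_{kl}=\lim J_{k_0+k,k_0+l}
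\]
exist for all $k,l\in\Z$. Apply Theorem \ref{conserved} with $W$ and $H$ fixed, and evaluate the low frequency parts by Theorem \ref{low}. Letting $T\to\infty$ and then $H\to\infty$ gives
\begin{equation}\label{limits}
\mathcal J_{kl}=\mathcal J_{00}-1+\delta_{kl}+\delta_{k+1,l},\qquad Q_{kl}=1+\delta_{kl}+q_{k+l},
\end{equation}
for some bounded sequence $q$.

Now average over any interval of fixed length $W$. Since $\int A_0=1$ and $\|A_0'-A_0\|\ll1/W$, \eqref{crossing} gives
\[
\lim\big(\|A_1\|^2+\|A_0-1\|^2\big)=\mathcal J_{00}-2+O(1/W).
\]
The left side is nonnegative, and $\mathcal J_{00}\le2$ by Proposition \ref{upper}. It follows that $\mathcal J_{00}=2$ and $\lim\|A_0-1\|^2\ll1/W$.

The first conclusion gives $Q_{k,k+1}=1$ for all $k$, so $q_s=0$ for odd $s$. The second gives $W^{-2}\sum_{k,l\in\WW}q_{k+l}\ll1/W$ for every interval $\WW$. Averaging this over translates of $\WW$ shows that, for each $s$, the sequences $j\mapsto q_{s\pm2j}$ have Ces\`aro mean zero.

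For a finitely supported real sequence $b$, put $q[b]=\sum q_{k+l}b_kb_l$. The limit of the integral in Theorem \ref{variance} is $|b|^2+q[b]$, so this quadratic form is nonnegative. Let $b^j$ be the translate of $b$ by $j$. Evaluating the form at $b^j-b^{-j}$ for large $j$ gives
\[
0\le2|b|^2+q[b^j]+q[b^{-j}]-2q[b].
\]
Averaging over $j$ gives $q[b]\le|b|^2$. This proves Theorem \ref{variance}.

The case $k_0=0$ shows that the measures $u^2|u_1|^2dz$ have total mass tending to $1$. Let $\chi\in C_c^\infty(M)$ with $|\chi|\le\frac12$. Applying Proposition \ref{upper} to both $\chi$ and $\sqrt{1-\chi^2}$ gives $\int\chi^2u^2|u_1|^2\to\int\chi^2$. Since $u_{-1}=-\overline u_1$, \eqref{parts} becomes
\[
\int\chi^2u^4=3\int\chi^2u^2|u_1|^2+O(1/T),
\]
and this also holds for $\chi=1$. Thus $u^4dz\to3\,dz$ vaguely, with convergence of the total mass. This proves Theorem \ref{fourth}.\qed

\subsection{Proofs of Theorem \ref{ladder} and Corollary \ref{balls}}

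The sum in Theorem \ref{ladder} runs over two intervals, each containing $2w\sinh r+O(1)$ integers. On them the weights $T|P_k|^2$ are bounded. Cut the intervals into blocks of fixed length $W$ and apply Theorem \ref{variance}, which by compactness is uniform over bounded $b$. Replacing each $|u_k|^2$ in \eqref{factor} by $1$ then changes the normalized sum by $O(W^{-1/2})+o(1)$ in $L^2(M)$. By \eqref{legendre},
\[
\frac{T\ell}{2w}\sum_{|\mu_k-cT|\le w}|P_k|^2\longrightarrow\frac{2\ell}{\pi\sqrt{1-c^2}} .
\]
Letting $W\to\infty$ proves the first assertion. The second follows from \eqref{factor}, \eqref{legendre} and Proposition \ref{upper}.

For the corollary, \eqref{leibniz} gives $\|\Pi_{\le\epsilon T}(p_{jj}-p_{00})\|\ll W\epsilon$ for $0\le j\le W$. Theorem \ref{variance} then gives
\[
\limsup_{T\to\infty}\|\Pi_{\le\epsilon T}(u^2-1)\|\ll W^{-1/2}+W\epsilon ,
\]
which is small if $W\approx\epsilon^{-1/2}$ and $\epsilon$ is small. Averaging over balls of radius $\rho$ is a contraction that fixes constants. Its multiplier at the eigenvalue $\frac14+t^2$ is a normalized Fourier transform of $(\cosh\rho-\cosh s)_+^{1/2}$, and is $O(1/(\rho t))$. So its norm on the range of $\Pi_{>\epsilon T}$ tends to zero.\qed

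\section{Proof of Theorem \ref{low}}\label{LOW}

\subsection{The Setup}

We use Iwasawa coordinates $g=\mathbf n(x)\mathbf a(y)\mathbf k(\theta)$ and the height $\hgt(g)=\max_{\gamma\in\Gamma}\operatorname{Im}(\gamma gi)$. The sets
\[
\mathcal S_Y=\{0\le x\le1,\ Y/2\le y\le2Y\},\qquad Y=1,2,4,\dots,
\]
cover $\GG$. Every vector in $\pi$ is an eigenfunction of the normalized Hecke operators $\mathsf T_n$, with real eigenvalues $\lambda(n)$. Put $\beta(n)=|\lambda(|n|)|$ and $\LL=L(1,\sym^2u)$. We use the following known facts.

\smallskip
(F1) For smooth $v\in\pi$,
\[
v(\mathbf n(x)\mathbf a(y))=\sum_{n\ne0}\frac{\lambda(|n|)}{\sqrt{|n|}}\KK_v(ny)e^{2\pi inx},\qquad \int_\R|\KK_v(s)|^2\frac{ds}{|s|}\asymp\frac{\|v\|^2}{\LL}.
\]
The element $X_2+\Theta$ acts on $\KK_v$ as multiplication by $2\pi is$. See \cite[\S2.2]{MV}.

\smallskip
(F2) We have $\beta(p^j)\le(j+1)p^{7j/64}$ \cite[Appendix 2]{Kim}, and
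\[
\sum_{p^j\le T^2}\frac{\beta(p^j)^8\log p}{p^j}\ll\log T .
\]
To see this, let $\alpha_p^{\pm1}$ be the Satake parameters, with $|\alpha_p|\ge1$, and let $s_1=1+1/\log T$. Since $\sym^4u$ is automorphic \cite{Kim}, the Hadamard product gives $-\frac{L'}L(s_1,\sym^4u\times\sym^4u)\ll\log T$. The coefficient of $p^{-js}\log p$ in this series is nonnegative and at least $|\alpha_p|^{8j}-1$. Now use $\beta(p^j)\le(j+1)|\alpha_p|^j$ for $j<20$ and the pointwise bound for $j\ge20$. Treating bounded primes separately, we also get $\sum_{p^j\le T^2}\beta(p^j)^8/p^j=o(\log T)$. Hence $\sum_{n\le T^2}\beta(n)^8/n\le T^{o(1)}$.

\smallskip
(F3) We have $\LL\gg\exp\big(\sum_{p\le T}(\beta(p)^2-1)/p\big)$. Indeed, every zero of $L(s,\sym^2u)$ is at distance $\gg1/\log T$ from $1$ \cite{GHL}, \cite[Theorem 5.44]{IK}. Comparing the sums over zeros at $s$ and at $s_1$ gives $L'/L\ll\log T$ on $[1,s_1]$, so $\LL\asymp L(s_1,\sym^2u)$. Finally $\log(\zeta(s_1)L(s_1,\sym^2u))\ge\sum_p\beta(p)^2p^{-s_1}$, which is at least $\sum_{p\le T}\beta(p)^2/p-O(1)$ by (F2).

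\smallskip
(F4) Soundararajan \cite{So} proved that $\sum_{n\le x/Y}\beta(n)^2\ll Y^{-1/2}\log(2Y)\sum_{n\le x}\beta(n)^2$ for $Y\ge1$, with an absolute constant. By (F1) and Parseval's identity, every $v\in\pi$ therefore satisfies
\[
\int_{\hgt\ge Y}|v|^2\ll Y^{-1/2}\log(2Y)\,\|v\|^2 .
\]

\smallskip
(F5) Let $v_j\in L^2(\GG)$ be smooth unit eigenfunctions of all $\mathsf T_n$. Any vague limit of the measures $|v_j|^2dg$ that is invariant under the diagonal group is a multiple of Haar measure \cite[Theorems 1.1 and 8.1]{Li}, \cite{BL}.

\smallskip
Fix $k$ with $|k|\le AT$. A \emph{packet} is a vector
\[
v=\sum_ja_ju_{k+j},\qquad a_j=T^{-1/4}\eta(j/\sqrt T),
\]
where $\eta$ stays in a bounded subset of $C_c^\infty(\R)$. Constants may depend on this subset and on $A$. Put
\[
c_*=\sqrt{T^2+k^2},\qquad \kappa=k/c_*,\qquad V=X_2+\kappa\Theta .
\]
Since $|\kappa|$ is bounded away from $1$, the element $V$ is conjugate to $\sqrt{1-\kappa^2}\,X_1$ by a bounded element of $G$. Let $\xi$ be the linear form on the Lie algebra with $\xi(X_1)=0$, $\xi(X_2)=-c_*$ and $\xi(\Theta)=k$.

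\begin{lemma}\label{packets}
If $v$ is a packet and $\mathfrak x$ is a bounded element of the Lie algebra, then
\[
T^{-1/2}(\mathfrak x-i\xi(\mathfrak x))v\qquad\text{and}\qquad v^\sharp=(V-i\xi(V))v
\]
are packets. If $\int|\eta|^2=1$, then $|v|^2dg\to dg$ weakly.
\end{lemma}

\begin{proof}
The coefficients of $u_{k+j}$ in $X_1v$, $X_2v$ and $\Theta v$ are
\[
\tfrac12(c_{k+j-1}a_{j-1}-c_{k+j}a_{j+1}),\qquad-\tfrac i2(c_{k+j-1}a_{j-1}+c_{k+j}a_{j+1}),\qquad i(k+j)a_j .
\]
The difference $c_{k+j}-c_*-\kappa j$ is a function of $j/\sqrt T$ which is bounded in $C^\infty_{\rm loc}$. The first assertion follows from Taylor's formula. In $Vv$ the terms $\kappa ja_j$ cancel, and the second difference of $a_j$ gains a factor $1/T$.

For $\phi\in C_c^\infty(\GG)$ we now have
\[
0=\langle\Omega(\phi v)-\phi\,\Omega v,v\rangle=2ic_*\int(V\phi)|v|^2+O(\sqrt T).
\]
Along a subsequence on which $\kappa$ converges, any limit of $|v|^2dg$ is thus invariant under a conjugate of the diagonal group. Apply (F5) to a fixed right translate of $v$, and use (F4).
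\end{proof}

Choose a smooth probability density $\varphi$ on the Lie algebra which has small support and is invariant under conjugation by $\mathbf k(\theta)$. For $H=1,2,4,\dots$ put
\[
\Sm_Hf(g)=\int f(g\exp(\mathfrak x/H))\varphi(\mathfrak x)\,d\mathfrak x ,
\]
and let $\nabla=(X_1,X_2,\Theta)$. The following is the main estimate. What matters is that the exponent $5/4$ exceeds $1$, so that the saving can be summed over dyadic $H$.

\begin{proposition}\label{key}
There is $\delta\in(0,1)$ such that, for packets $v,v'$, all $H\le T^{3/5}$ and all $Y$,
\[
E(H,Y):=H^{-3}\int_{\mathcal S_Y}\big|\nabla\Sm_H(v\overline{v'})\big|^2\ll Y^{-\delta}(\log2H)^{-5/4}.
\]
\end{proposition}

Before using it we fix a convention. On the range of $\Pi_{>1}$ put $t=(\Omega-\frac14)^{1/2}$ and
\[
r_m=\big(t^2+(m+\tfrac12)^2\big)^{1/2},\qquad\text{so that }\ \|r_{m+1}-r_m\|\le1 .
\]
The unitary part of $R$ commutes with $t$ and identifies all the weight spaces in this range with one Hilbert space. With this identification,
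\begin{equation}\label{identify}
R=r_m\ \text{ from weight $m$ to $m+1$},\qquad L=-r_m\ \text{ from weight $m+1$ to $m$}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{low}]
By conjugation we may assume $m\ge0$. Take $\eta\ge0$ with $\int\eta^2=1$, supported in an interval about $0$ which is small in terms of $K$. Let $f=|v|^2$, and let $f_j$ be its component of weight $j$.

The operator $\Sm_H$ commutes with $\Omega$ and $\Theta$. On the subspace where $\Omega\le\frac14+4H^2$ and the weight is at most $H$ in absolute value, $\nabla^*\nabla=\Omega-2\Theta^2\le7H^2$. If $\varphi$ has small enough support, then
\begin{equation}\label{invert}
\|\Sm_H-1\|\le\tfrac12\quad\text{on this subspace.}
\end{equation}

\emph{Bounded frequencies.} Fix $H_0>m+1$ and let $F=\Sm_{H_0}f$. By Lemma \ref{packets}, $F\to1$ locally uniformly. Put $\omega_Y=(Y\int_{\mathcal S_Y}F^2)^{1/2}$. Integrating $y\partial_yF$ and using Proposition \ref{key} gives $\omega_{2Y}\le\omega_Y+O(Y^{(1-\delta)/2})$. Hence $\int_{\mathcal S_Y}F^2\ll Y^{-\delta}$, and so $F\to1$ in $L^2$. By \eqref{invert}, $\Pi_{\le H_0}(f_j-\delta_{j,0})\to0$ for $j=m,m+1$.

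\emph{Intermediate frequencies.} This step is a discrete form of velocity averaging \cite{GLPS}. Let $H_0\le H\le T^{3/5}$. Let $x_j$ and $y_j$ be the weight $j$ components of $f$ and $Vf$, projected to $H<t\le2H$. Since $Vf=2\re(v^\sharp\overline v)$, Proposition \ref{key} and \eqref{invert} give
\begin{equation}\label{sumxy}
\sum_{0\le j\le H}\big(\|x_j\|^2+\|y_j\|^2\big)\ll H(\log H)^{-5/4}.
\end{equation}
By \eqref{identify},
\begin{equation}\label{recurrence}
r_jx_{j+1}+r_{j-1}x_{j-1}-2\kappa jx_j=2iy_j .
\end{equation}
For $0\le j<H$ put
\[
\mathcal E_j=\langle r_jx_j,x_j\rangle+\langle r_jx_{j+1},x_{j+1}\rangle-2\kappa j\re\langle x_j,x_{j+1}\rangle\asymp H\big(\|x_j\|^2+\|x_{j+1}\|^2\big).
\]
Pairing \eqref{recurrence} with $x_{j+1}-x_{j-1}$ and taking real parts gives
\[
|\mathcal E_j-\mathcal E_{j-1}|\ll\|y_j\|^2+\|x_{j-1}\|^2+\|x_j\|^2+\|x_{j+1}\|^2 .
\]
So \eqref{sumxy} bounds both the mean and the total variation of $\mathcal E_j$. It follows that $\|x_j\|^2\ll(\log H)^{-5/4}$ for every $0\le j\le H$. The sum of this bound over dyadic $H\ge H_0$ is $O((\log H_0)^{-1/4})$. Since $H_0$ is arbitrary, with $\Pi=\Pi_{\le K\sqrt T}$ we obtain
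\begin{equation}\label{averaged}
\Pi(f_j-\delta_{j,0})\to0\qquad(j=m,m+1).
\end{equation}

\emph{Removing the average.} Let
\[
z_i=\big(\Pi(p_{k+i+m,k+i}-\delta_{m,0}),\ \Pi p_{k+i+m+1,k+i}\big).
\]
By \eqref{leibniz}, $\|z_{i+1}-z_i\|\ll KT^{-1/2}(\|z_i\|+\|z_{i+1}\|)$. By the choice of $\eta$ it follows that $\|z_i-z_0\|\le\frac14\|z_0\|$ whenever $a_i\ne0$. Now $f_j=\sum_ia_{i+j}a_i\,p_{k+i+j,k+i}$, and these weights are nonnegative with sum tending to $1$. So \eqref{averaged} forces $z_0\to0$.
\end{proof}

\subsection{Reduction to Two Arithmetic Lemmas}

Call $H\ge16$ \emph{sparse} if
\[
\sum_{p\le H,\ \beta(p)>1/100}\frac1p\le\frac1{20}\log\log H .
\]
The first lemma treats the other scales. For a fixed constant $C_0$, let $\mathcal T\subset G$ consist of the matrices whose diagonal entries are bounded by $C_0$ and whose off-diagonal entries are bounded by $C_0/H$. Put $m_v(g)=\int_{\mathcal T}|v(gg')|^2dg'$.

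\begin{lemma}\label{tubes}
If $H\ge16$ is not sparse, then every unit vector $v\in\pi$ satisfies
\[
\int_{\mathcal S_Y}m_v^2\ll Y^{O(1)}H^{-3-1/250}.
\]
\end{lemma}

For the second lemma put
\[
\Psi_p=1+2\beta(p)^2-3\beta(p)^{4/3},\qquad\Psi=\sum_{p\le T}\frac{\Psi_p}p .
\]
The inequality of arithmetic and geometric means gives
\begin{equation}\label{amgm}
\Psi_p\ge0,\qquad\Psi_p\ge\tfrac34-2\beta(p)^2 .
\end{equation}
Cut $[X,2X]$ into $H$ intervals $I$ of equal length, and define
\[
S_X(h)=\frac1H\sum_I\Big(\frac1{|I|}\sum_{n\in I}\beta(n)\beta(n+h)\Big)^2 .
\]

\begin{lemma}\label{sieve}
Let $T^{0.9}\le X\le T^{1.1}$, $H\le T^{3/5}$ and $1\le H'\le T^{2/3}$. Let $\mathcal P$ be the set of primes $p\le H'$ with $\beta(p)\le1/100$. Then
\[
S_X(0)\ll\LL^2e^{3\Psi/4},\qquad\frac1{H'}\sum_{1\le h\le H'}S_X(h)\ll\LL^2\exp\Big(-\Psi-\frac25\sum_{p\in\mathcal P}\frac1p\Big).
\]
\end{lemma}

We have $\Psi_p\ge0.99$ for $p\in\mathcal P$. So if $H$ is sparse and $H'\ge\sqrt H$, the last bound is $O(\LL^2(\log H)^{-5/4})$.

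\begin{proof}[Proof of Proposition \ref{key}]
Write $F=\Sm_H(v\overline{v'})$.

\emph{Step 1: Fourier coefficients in $x$.} For each $\theta$ let $\nu$ be the measure
\[
\big(|\KK_{\pi(\mathbf k(\theta))v}(s)|^2+|\KK_{\pi(\mathbf k(\theta))v'}(s)|^2\big)\,ds/|s| .
\]
Put $\xi_\theta=\xi(\mathrm{Ad}(\mathbf k(\theta))^{-1}(X_2+\Theta))=k-c_*\cos\theta$. By (F1) and Lemma \ref{packets}, for every $j\ge0$,
\begin{equation}\label{localized}
\int\big|(2\pi s-\xi_\theta)/\sqrt T\big|^{2j}d\nu(s)\ll_j\LL^{-1}.
\end{equation}
Let $\omega(s)=H\nu(s\cdot[e^{-1/H},e^{1/H}])$, and put
\[
b_n(y)=\beta(n)\sqrt{\omega(ny)/|n|},\quad b_0=0,\qquad B_h(y,\theta)=\sum_nb_n(y)b_{n+h}(y).
\]
Both $F$ and the components of $H^{-1}\nabla F$ are integrals of $v\overline{v'}$ at the points $\mathbf n(x+yx')\mathbf a(yy')\mathbf k(\theta')$. The weight is $H^3$ times a bump adapted to $|x'|,|\log y'|,|\theta'-\theta|\le1/H$. Insert (F1), integrate by parts in $x'$, and apply Cauchy--Schwarz in $y'$. The $h$th Fourier coefficient in $x$ of each of these functions is then
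\begin{equation}\label{coefficient}
\ll(1+|h|y/H)^{-1000}\,H\int_{|\theta'-\theta|\le1/H}B_h(y,\theta')\,d\theta' .
\end{equation}

Let $\|\cdot\|_*$ be the norm of $L^2(dy/y)$ on a range $y\asymp y_0$, where $y_0\ge T^{-1/100}$. For nonnegative $\gamma_n$, Minkowski's inequality in the variable of $\nu$ gives
\begin{equation}\label{minkowski}
\Big\|\sum_n\gamma_n\omega(ny)\Big\|_*^2\ll\frac{H^2}{\LL^2}\int_\R\Big(\sum_{n/s\in[e^{-1/H},e^{1/H}]}\gamma_n\Big)^2\frac{ds}{|s|}.
\end{equation}

We first prove a crude bound. For all $\theta$ and $1\le H'\le T$,
\begin{equation}\label{crude}
\sum_{|h|\le H'}\|B_h\|_*^2\le T^{o(1)}(H+H').
\end{equation}
By \eqref{localized}, the terms with $|n|>T^{3/2}$ are negligible. Let $b^X$ be the part of $b$ with $X\le|n|<2X$. By \eqref{minkowski}, Cauchy--Schwarz, (F2) and (F3), the function $|b^X|_{\ell^2}^2$ has squared norm at most $T^{o(1)}(1+H/X)$. For $X\le X'$, Cauchy--Schwarz and Young's inequality give
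\[
\sum_{|h|\le H'}\Big(\sum_nb^X_nb^{X'}_{n+h}\Big)^2\ll\min(H',X)\,|b^X|_{\ell^2}^2|b^{X'}|_{\ell^2}^2 .
\]
Since $\min(H',X)(1+H/X)\le H+H'$, this proves \eqref{crude}.

Next let $y_0\le T^{1/100}$. The set of $\theta$ with $|\xi_\theta|\le T^{0.95}$ has measure $O(T^{-0.05})$, and there we use \eqref{crude}. For the other $\theta$, \eqref{localized} confines $n$ and $n+h$ to one sign and to size $X\asymp|\xi_\theta|/y_0$, up to a negligible error. Use $2\sqrt{\omega\omega'}\le\omega+\omega'$ and \eqref{minkowski}. For $|h|\le T^{2/3}$ we find that $\|B_h\|_*^2$ is bounded by $O(1)$ terms $\LL^{-2}S_X(|h|)$, again up to a negligible error. Lemma \ref{sieve} applies to these terms. Larger $h$ are negligible in \eqref{coefficient}.

\emph{Step 2: the expansion at height $Y$.} Take $y_0=Y$ and use Parseval's identity. The bound \eqref{crude} gives $E(H,Y)\le T^{o(1)}/Y$, which suffices if $Y>T^{1/100}$. From now on let $Y\le T^{1/100}$. Step 1 gives
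\begin{equation}\label{high}
E(H,Y)\ll\frac{e^{3\Psi/4}}{HY}+\frac\sigma Y+T^{-1/50}.
\end{equation}
Here $\sigma=(\log H)^{-5/4}$ if $H$ is sparse and $Y\le\sqrt H$, and $\sigma=1$ otherwise. The first term comes from $h=0$.

\emph{Step 3: the expansion at height $1/Y$.} We can avoid $h=0$ at the cost of a power of $Y$. The union of $Y$ consecutive translates of $\mathcal S_Y$ is $\mathbf a(Y)\mathcal S_1$. For $j=0,1,2$ let $\gamma_j\in\Gamma$ be the map $z\mapsto-1/(z-jY)$. It sends $\mathbf a(Y)\mathcal S_1$ into $\{|x|\ll1,\ y\asymp1/Y\}$.

Let $g=\mathbf a(Y)g'$ with $g'\in\mathcal S_1$. The three numbers $(y\partial_xF)(\gamma_jg)$ are derivatives of $F$ at $g$ along three nilpotent elements. These elements depend only on $g'$, and no two are proportional, so they form a basis of the Lie algebra. Hence $|\nabla F(g)|\ll\sum_j|(y\partial_xF)(\gamma_jg)|$, and
\[
\int_{\mathcal S_Y}|\nabla F|^2\ll\iiint_{0\le x\le1,\ y\asymp1/Y}|y\partial_xF|^2\,dx\,\frac{dy}y\,d\theta .
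\]
Only $h\ne0$ contributes on the right. Step 1 with $y_0=1/Y$ gives
\begin{equation}\label{lowchart}
E(H,Y)\ll Ye^{-\Psi}+T^{-1/50}.
\end{equation}
The minimum of the first terms of \eqref{high} and \eqref{lowchart} is at most their geometric mean with weights $\frac47$ and $\frac37$. In that mean $\Psi$ cancels, so
\begin{equation}\label{combined}
E(H,Y)\ll Y^{-1/7}H^{-4/7}+\sigma/Y+T^{-1/50}.
\end{equation}
This proves the proposition if $H<16$, if $H$ is sparse, or if $Y>\sqrt H$.

\emph{Step 4: scales that are not sparse.} Since $V|v|^2=2\re(v^\sharp\overline v)$,
\[
|v(g)|^2\le\int_0^1\big(2|v|^2+|v^\sharp|^2\big)(g\exp sV)\,ds ,
\]
and likewise for $v'$. Choose a bounded $g_0$ with $V=\sqrt{1-\kappa^2}\,\mathrm{Ad}(g_0)X_1$. Average over a ball of radius $1/H$. If $C_0$ is large enough, we get $|\nabla F(g)|\ll H^3\sum m_{v''}(gg_0)$. Here $v''$ runs over the translates by $g_0^{-1}$ of $v$, $v^\sharp$, $v'$ and $v'^\sharp$. Lemma \ref{tubes} gives $E(H,Y)\ll Y^{O(1)}H^{-1/250}$, and \eqref{combined} gives $E(H,Y)\ll Y^{-1/7}$. A suitable geometric mean of these bounds is $O((HY)^{-\delta})$.
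\end{proof}

\subsection{Amplification on Unions of Tubes}

\begin{proof}[Proof of Lemma \ref{tubes}]
We may assume that $H$ is large. In this proof $o(1)$ refers to $H\to\infty$ and is uniform in $u$.

The relation $\mathsf T_2v=\lambda(2)v$ expresses $v$ at a point with coordinate $2y$ through its values at three left translates, with coordinates $y$, $y/2$ and $y/2$. The coefficients are bounded. Left translations commute with the right average defining $m_v$. By induction on $Y$, it is therefore enough to treat $Y=1$.

Let $\mathcal C\subset G$ be a fixed compact set containing $\mathcal S_1\mathcal T$. Cut $\mathbb P^1(\R)$ into $H$ equal arcs. Partition $\mathcal C$ into \emph{cells} $\tau$ according to the arcs that contain the two columns of the matrix. For a union $S$ of $\#S$ cells put $m(S)=\int_S|v|^2$. Each cell has measure $O(H^{-2})$, and $g\mathcal T$ meets only $O(1)$ cells, all near the cell of $g$. So it suffices to prove
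\begin{equation}\label{cells}
\sum_\tau m(\tau)^2\ll H^{-1.004}.
\end{equation}
Note that $\sum_\tau m(\tau)\ll1$. Put $D=H^{0.99}$ and $Q=H^{0.015}$.

\emph{The amplifier.} The primes $p\le H$ with $\log p\notin[(\log H)^{0.01},(\log H)^{0.99}]$ have reciprocal sum at most $0.02\log\log H+O(1)$. Since $H$ is not sparse, some interval $(P,2P]$ meeting the remaining range contains $\gg P/\log P$ primes with $\beta(p)>1/100$. Consider products of $j=\lfloor\log D/\log2P\rfloor$ distinct such primes. They give
\[
\Lambda:=\sum_{d\le D}\beta(d)\ge\Big(\frac{P}{O(j\log P)}\Big)^j\ge DH^{-o(1)}.
\]
Let $\mathsf A=\sum_{d\le D}\operatorname{sgn}(\lambda(d))\mathsf T_d$ and $\phi(g)=\sum_{\gamma\in\Gamma}(1_Sv)(\gamma g)$. Then
\[
\Lambda\,m(S)=\langle\mathsf A\phi,v\rangle\le\|\mathsf A\phi\|.
\]
By the Hecke relations, $\mathsf A^2$ is a combination of the $\mathsf T_n$ with $n\le D^2$, with coefficients at most $H^{o(1)}D/\sqrt n$. Unfold $\langle\mathsf T_n\phi,\phi\rangle$ and use $2|v(g)v(\gamma g)|\le|v(g)|^2+|v(\gamma g)|^2$. Replacing $\gamma$ by its adjugate in the second term, we get
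\[
|\langle\mathsf T_n\phi,\phi\rangle|\le n^{-1/2}\int_S|v(g)|^2\,\#\{\gamma\in M_2(\Z):\det\gamma=n,\ \gamma g\in S\}\,dg .
\]
The matrices counted here have Euclidean norm $|\gamma|\asymp\sqrt n$. Hence
\begin{equation}\label{amplified}
m(S)\le\frac{H^{o(1)}}D\,\sup_{g\in S}\ \sup_{1\le\rho\ll D}\ \rho^{-2}\sum_{\tau\subset S}n(g,\tau,\rho),
\end{equation}
where $n(g,\tau,\rho)$ counts the integer matrices with $\det\gamma>0$, $|\gamma|\le\rho$ and $\gamma g\in\tau$.

\emph{Counting.} Fix $g_\tau\in\tau$, and let $\mathcal V$ be the plane of matrices $g_\tau\,\mathrm{diag}(*,*)\,g^{-1}$. The matrices counted by $n(g,\tau,\rho)$ lie in the convex body
\[
\mathcal B=\{\gamma\in M_2(\R):|\gamma|\le\rho,\ \mathrm{dist}(\gamma,\mathcal V)\le C\rho/H\}
\]
for a fixed $C$. Since $\rho\ll H$, we have $n(g,\tau,\rho)\ll\rho^2$. So by \eqref{amplified} every cell satisfies
\begin{equation}\label{onecell}
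m(\tau)\le H^{-0.99+o(1)}.
\end{equation}

Now suppose that $\rho\ge Q^2$ and $n(g,\tau,\rho)\ge\rho^2/Q$. We claim that there is a nonzero integral linear form on $M_2(\R)$ of norm $O(Q)$ whose restriction to $\mathcal V$ has norm $O(Q/H)$.

Let $s_1\le\dots\le s_4$ be the successive minima of $\mathcal B$, attained at independent integer matrices $\gamma_i$. By Minkowski's second theorem $s_1s_2s_3s_4\asymp H^2/\rho^4$. The number of lattice points in $\mathcal B$ is $O(\prod_i\max(1,1/s_i))$. If $s_2>1$ this is $O(\rho)$, and if $s_4\le1$ it is $O(\rho^2H^{-0.02})$. Both cases contradict our assumption, so two cases remain.
\begin{itemize}
\item If $s_3\le1<s_4$, then $s_1s_2s_3\ll Q/\rho^2$. We take the exterior product with $\gamma_1\wedge\gamma_2\wedge\gamma_3$.
\item If $s_2\le1<s_3$, then $s_1s_2\ll Q/\rho^2$. We take the exterior product with $\gamma_1\wedge\gamma_2\wedge e$, where $e$ is a standard basis matrix independent of $\gamma_1$ and $\gamma_2$.
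\end{itemize}
Each $\gamma_i$ has size $O(s_i\rho)$ along $\mathcal V$ and $O(s_i\rho/H)$ across it. Since $\dim\mathcal V=2$ and $\rho\ll H$, the claimed bounds follow in both cases.

Write the form as $\gamma\mapsto\mathrm{tr}(B\gamma)$, with $B\in M_2(\Z)$ and $0<|B|\ll Q$. Then $g^{-1}Bg_\tau$ has diagonal entries $O(Q/H)$. In other words, $B$ maps each column of $g_\tau$ to a multiple of the opposite column of $g$, up to $O(Q/H)$.

If $\det B\ne0$, then $|B^{-1}|\ll Q$. So $B$ and $g$ determine the directions of the columns of $g_\tau$ to within $O(Q^2/H)$. For a given $g$, such matrices $B$ account for $O(Q^8)$ cells in total.

Suppose that $\det B=0$. One off-diagonal entry of $g^{-1}Bg_\tau$ is $\gg1$. So some column of $g$ makes an angle $O(Q/H)$ with the image of $B$, which is spanned by an integer vector $\mathbf x$ with $|\mathbf x|\ll Q$. Call a cell \emph{cuspidal} if it contains a matrix $g$ with this property.

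\emph{Cells that are not cuspidal.} Let $S$ be a union of such cells. For $\rho<Q^2$ the sum in \eqref{amplified} is trivially $O(\rho^4)$. For larger $\rho$ it is $O(\rho^2(\#S/Q+Q^8))$. Therefore
\[
m(S)\le H^{o(1)}\big(H^{-1.005}\,\#S+H^{-0.87}\big).
\]
Apply this to the non-cuspidal cells with $m(\tau)\ge H^{-1.004}$. The first term can be absorbed on the left, so these cells have total mass at most $H^{-0.87+o(1)}$. Their contribution to \eqref{cells} is thus $O(H^{-1.7})$. The other non-cuspidal cells contribute $O(H^{-1.004})$.

\emph{Cuspidal cells.} For $g$ in such a cell, $g^{-1}\mathbf x$ has one coordinate $O(Q)$ and the other $O(Q^2/H)$. Let $a=\mathbf a(H/Q)$. For one choice of sign, $|(ga^{\pm1})^{-1}\mathbf x|^2\ll Q^3/H$. This means that $\hgt(ga^{\pm1})\gg H/Q^3$. By (F4), applied to $\pi(a^{\mp1})v$, the cuspidal cells have total mass $O(H^{-0.4})$. By \eqref{onecell} they contribute $O(H^{-1.3})$ to \eqref{cells}.
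\end{proof}

\subsection{The Sieve}

We use the standard upper bound sieve \cite[Theorem 2.2]{HR}. In an interval of length $x$, the number of integers that avoid $\nu_p\le2$ given classes modulo each prime $p\le x$ is $O(x\prod_p(1-\nu_p/p))$.

\begin{proof}[Proof of Lemma \ref{sieve}]
\emph{Decomposition.} Let $Z=T^{1/100}$. For $i=0,1,2,\dots$ put $U=100\cdot2^i$ and $y=T^{1/U}$, as long as $y\ge(\log T)^{100}$. Let $a_1$ and $a_2$ be the $y$-smooth parts of $n$ and $n+h$. When $h=0$ we put $a_2=1$ instead. Assign $n$ to the first $i$ for which $a_1a_2\le Z$.

If $n$ is not assigned, then $n$ or $n+h$ has a $(\log T)^{200}$-smooth divisor larger than $\sqrt Z$. By Rankin's trick, the proportion of such $n$ is
\[
\ll Z^{-1/800}\prod_{p\le(\log T)^{200}}(1-p^{-399/400})^{-1}=Z^{-1/800}T^{o(1)}.
\]
By Cauchy--Schwarz and (F2), they contribute a negative power of $T$ to $S_X(h)$. This is acceptable, since $\LL\gg1/\log T$ and $\Psi=o(\log T)$.

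By Minkowski's inequality it now suffices to treat each class, with an extra factor $\exp(O(U)-\delta'U\log U)$ for a fixed $\delta'>0$. Fix a class. Put $\alpha=0$ if $i=0$, and $\alpha=\log U/(4\log y)$ otherwise. Then $\alpha\le1/400$ and $Z^{-\alpha}\ll\exp(-U\log U/400)$. For $p\le y$ convexity gives $p^\alpha-1\le U^{1/4}\log p/\log y$. H\"older's inequality and (F2) give $\sum_{p\le y}\beta(p)^2\log p/p\ll U^{1/4}\log y$. Using (F2) once more, we get
\begin{equation}\label{OU}
\sum_{p\le y}\frac{(1+\beta(p)^2)(p^\alpha-1)}p+\sum_{y<p\le y^2}\frac{p^\alpha}p+\sum_{p>y,\ p^j\le T^2}\frac{1+\beta(p^j)^8}{p^j}\ll U .
\end{equation}
In particular, summing over integers $b$ with no prime factor up to $y$,
\begin{equation}\label{rough}
\sum_{b\le T^2}\beta(b)^8/b\le e^{O(U)}.
\end{equation}

If $i\ge1$, multiply $a_1$ and $a_2$ by prime factors of $n$ and $n+h$ from $(y,y^2]$, one at a time, until the product exceeds $Z$. This gives $y^2$-smooth divisors $d_1\mid n$ and $d_2\mid n+h$, with $y$-smooth parts $a_1$ and $a_2$, such that
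\begin{equation}\label{witness}
d_1d_2\le Z^2,\qquad(d_1d_2/Z)^\alpha\ge1 .
\end{equation}
If $i=0$, this holds with $d_j=a_j$. If $h=0$, we keep $d_2=1$. Since $|I|/Z^2\ge y$, we may sieve $I$ by the primes up to $y$ inside any progression modulo $[d_1,d_2]$.

\emph{The case $h\ge1$.} Define multiplicative functions
\[
\varpi(n)=100^{-\#\{p\in\mathcal P:\ p\mid n\}},\qquad\widetilde\beta=\beta^{4/3}\varpi^{-1/3}.
\]
Then $\widetilde\beta(p^j)\ll p^{j/6}$, and $\widetilde\beta(p)\le1/100$ for $p\in\mathcal P$. By H\"older's inequality, the class contributes at most $\mathcal A^{3/4}\mathcal R^{1/4}$ to $|I|^{-1}\sum_I\beta(n)\beta(n+h)$, where
\[
\mathcal A=\frac1{|I|}\sum_{\substack{n\in I\\ \text{class }i}}\widetilde\beta(a_1)\widetilde\beta(a_2),\qquad
\mathcal R=\frac1{|I|}\sum_{n\in I}\varpi(a_1)\varpi(a_2)\,\beta\Big(\frac n{a_1}\Big)^4\beta\Big(\frac{n+h}{a_2}\Big)^4 .
\]
By \eqref{witness} and the sieve,
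\[
\mathcal A\ll\sum_{(d_1,d_2)\mid h}\frac{\widetilde\beta(a_1)\widetilde\beta(a_2)}{[d_1,d_2]}\Big(\frac{d_1d_2}Z\Big)^\alpha\prod_{p\le y,\ p\nmid d_1d_2h}\Big(1-\frac1p\Big)^2 ,
\]
where we may let $d_1,d_2$ run over all $y^2$-smooth integers. The sum is $Z^{-\alpha}$ times an Euler product. A prime $p\mid h$ contributes $1+O(p^{-1/2})$. Any other prime $p\le y$ contributes $1+2(\widetilde\beta(p)p^\alpha-1)/p+O(p^{-3/2})$. The remaining primes contribute $1+O(p^{\alpha-1})$. So \eqref{OU} gives
\[
\mathcal A\ll Z^{-\alpha}\exp\Big(2\sum_{p\le y}\frac{\widetilde\beta(p)-1}p+O(U)\Big)\prod_{p\mid h}\big(1+O(p^{-1/2})\big).
\]
The cube of the last product has bounded mean over $h\le H'$.

The summand of $\mathcal R$ is at most $\varpi(a_2)\beta(n/a_1)^8+\varpi(a_1)\beta((n+h)/a_2)^8$. In the first term, fix $n$ and average over $h$. Choose a random subset of $\mathcal P\cap[1,y]$, keeping each prime with probability $0.99$. Then $\varpi(a_2)$ is the probability that $n+h$ has no prime factor in this subset, so the sieve applies. Next sum over $n$ using \eqref{rough}. The second term is treated in the same way, with $n+h$ fixed. Thus the mean of $\mathcal R$ over $I$ and $h$ is
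\[
\ll\exp\Big(O(U)-0.99\sum_{p\in\mathcal P,\ p\le y}\frac1p\Big).
\]
By Cauchy--Schwarz, the mean of $\mathcal A^{3/2}\mathcal R^{1/2}$ is therefore
\[
\ll Z^{-3\alpha/2}\exp\Big(3\sum_{p\le y}\frac{\beta(p)^{4/3}-1}p-\frac25\sum_{p\in\mathcal P,\ p\le y}\frac1p+O(U)\Big).
\]
By \eqref{OU} we may extend both sums to $p\le T$. Since $3(\beta(p)^{4/3}-1)=2(\beta(p)^2-1)-\Psi_p$, the required bound follows from (F3).

\emph{The case $h=0$.} Write $n=ab$ with $a=a_1$. Fix $a$. By \eqref{witness}, the sieve and \eqref{OU}, the proportion of $b\in I/a$ for which $ab$ is in the class and has smooth part $a$ is $O((a/Z)^\alpha e^{O(U)}/\log T)$. Apply H\"older's inequality in $b$ and Minkowski's inequality in $a$. The class contributes to $S_X(0)^{1/2}$ at most
\[
\frac{Z^{-3\alpha/4}e^{O(U)}}{(\log T)^{3/4}}\sum_{a\le Z}\beta(a)^2a^{\alpha-1}\Big(\sum_{X/a\le b\le2X/a}\frac{\beta(b)^8}b\Big)^{1/4},
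\]
where $a$ is $y$-smooth and $b$ has no prime factor up to $y$. For a function $f$ on the $y$-smooth integers, define
\[
\langle f\rangle=\Big(\sum_{1\le j\le\log T}\Big(\sum_{e^{j-1}\le a<e^j}\frac{f(a)}a\Big)^{4/3}\Big)^{3/4}.
\]
By H\"older's inequality and \eqref{rough}, the sum over $a$ above is at most $e^{O(U)}\langle\beta(a)^2a^\alpha\rangle$.

Let $f$ be multiplicative and supported on squarefree $y$-smooth integers, with $f(p)=\min(\beta(p)^2,1)$. Let $f_1$ be multiplicative and supported on $y$-smooth integers, with $f_1(p)=\beta(p)^2p^\alpha-f(p)$ and $f_1(p^j)=\beta(p^j)^2p^{j\alpha}$ for $j\ge2$. Then $\beta(a)^2a^\alpha\le(f*f_1)(a)$. Young's inequality and \eqref{OU} give
\[
\langle\beta(a)^2a^\alpha\rangle\ll\langle f\rangle\sum_d\frac{f_1(d)}d\ll\langle f\rangle\exp\Big(\sum_{p\le y}\frac{\beta(p)^2-f(p)}p+O(U)\Big).
\]
Since $0\le f\le1$, we have $\sum_{a\le x}f(a)\ll x(\log2x)^{-1}\exp(\sum_{p\le x}f(p)/p)$ \cite[Theorem III.3.5]{Te}. By \eqref{amgm}, $f(p)\ge\frac9{32}-\frac38\Psi_p$ for $p\le y$. So the $j$th inner sum in $\langle f\rangle$ is
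\[
\ll\frac1j\Big(\frac j{\log y}\Big)^{9/32}\exp\Big(\sum_{p\le y}\frac{f(p)}p+\frac38\Psi\Big).
\]
Because $9/32>1/4$, the $\ell^{4/3}$ norm of $j^{-1}(j/\log y)^{9/32}$ over $j\le\log T$ is $O(U(\log T)^{-1/4})$. Altogether the class contributes to $S_X(0)^{1/2}$ at most
\[
Z^{-3\alpha/4}e^{O(U)}e^{3\Psi/8}\,\frac1{\log T}\exp\Big(\sum_{p\le y}\frac{\beta(p)^2}p\Big).
\]
By (F3) this is $O(Z^{-3\alpha/4}e^{O(U)}e^{3\Psi/8}\LL)$, as required.
\end{proof}

\section{Proof of Theorem \ref{conserved}}\label{CONSERVED}

Let $P_{kl}$ be the image of $\Pi_{>H}\chi p_{kl}$ under the identification \eqref{identify}, so that $\|P_{kl}\|\ll N$. In this section $J$ means $J^{>H}$, and $O(\cdot)$ may denote a vector of the stated norm. Put $m=k-l$. Since $R\chi$ and $L\chi$ are bounded, \eqref{leibniz} becomes
\begin{equation}\label{system}
\begin{aligned}
r_mP_{kl}&=c_kP_{k+1,l}-c_{l-1}P_{k,l-1}+O(N),\\
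r_mP_{k+1,l}&=c_kP_{kl}-c_lP_{k+1,l+1}+O(N).
\end{aligned}
\end{equation}
Let $c$ be any one of the numbers $c_j$ with $j\in\WW$. All the coefficients on the right are $c+O(W)$, so
\begin{equation}\label{flat}
\begin{aligned}
P_{k+1,l}-P_{k,l-1}&=c^{-1}r_mP_{kl}+O(NW/T),\\
P_{k+1,l+1}-P_{kl}&=-c^{-1}r_mP_{k+1,l}+O(NW/T).
\end{aligned}
\end{equation}

\emph{A step in both indices.} We have
\begin{align*}
J_{k+1,l+1}-J_{kl}={}&\re\langle P_{k+2,l+2}-P_{kl},P_{k+1,l+1}\rangle\\
&+\re\langle P_{k+2,l+1}+P_{k+1,l},P_{k+2,l+1}-P_{k+1,l}\rangle .
\end{align*}
Insert \eqref{flat} in the two differences. The main terms cancel because $r_m$ is self-adjoint, and so
\begin{equation}\label{diagonal}
J_{k+1,l+1}-J_{kl}\ll N^2W/T .
\end{equation}

\emph{A step in the second index.} Write
\[
a=P_{kl},\qquad s=P_{k+1,l},\qquad b=P_{k,l-1},\qquad d=P_{k+1,l-1},
\]
and put $\gamma=c_k-c_{l-1}$ and $\epsilon=W/T+1/H$. Note that $\gamma=O(W)$. By definition $J_{k,l-1}=\|d\|^2+\re\langle b,s\rangle$. By \eqref{flat},
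\[
J_{kl}=\|a\|^2+\|s\|^2-c^{-1}\re\langle r_ma,s\rangle+O(N^2\epsilon)=\|a\|^2+\re\langle b,s\rangle+O(N^2\epsilon).
\]
Hence
\begin{equation}\label{difference}
J_{k,l-1}-J_{kl}=\re\langle d+a,d\rangle-\re\langle d+a,a\rangle+O(N^2\epsilon).
\end{equation}

Add the first equation of \eqref{system} at $(k,l)$ to the second at $(k,l-1)$. This gives $r_{m+1}d+r_ma=\gamma(b+s)+O(N)$. Since $r_m\ge H$ and $\|r_{m+1}-r_m\|\le1$,
\[
d+a=\gamma r_m^{-1}(b+s)+O(N/H).
\]
In particular $\|d+a\|\ll NW/H$, which proves \eqref{consQ}.

This bound is too weak to be summed over $W$ steps, but its main term telescopes. By \eqref{flat} and $W\le H$, we have $\gamma r_m^{-1}(s-b)=O(NW/T)$. Therefore
\[
d+a=2\gamma r_m^{-1}b+O(N\epsilon)=2\gamma r_m^{-1}s+O(N\epsilon).
\]
Use the first expression in the first term of \eqref{difference}, and the second in the second term. Define
\[
C_{kl}=2(c_k-c_l)\re\langle r_{k-l}^{-1}P_{kl},P_{k+1,l}\rangle .
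\]
Since $|c_l-c_{l-1}|\le1$ and $\|r_{m+1}^{-1}-r_m^{-1}\|\le H^{-2}$, we obtain
\[
J_{k,l-1}-J_{kl}=C_{k,l-1}-C_{kl}+O(N^2\epsilon).
\]
Now $C_{kl}\ll N^2W/H$, so summing over the second index gives $J_{kl}=J_{kk}+O(N^2W\epsilon)$. Summing \eqref{diagonal} gives $J_{kk}=J_{k'k'}+O(N^2W^2/T)$. Together these prove \eqref{consJ}.\qed

\begin{thebibliography}{WXZ2}

\bibitem[Ad]{Ad} A. Adve, J. Bonifacio, P. Kravchuk, D. Maz\'a\v c, S. Pal, A. Radcliffe and G. Rogelberg, \emph{Weyl bound for trilinear periods via conformal bootstrap}, preprint (2025).

\bibitem[BR]{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).

\bibitem[BS]{BS} M. Blair and C. Sogge, \emph{Refined and microlocal Kakeya--Nikodym bounds for eigenfunctions in two dimensions}, Anal. PDE 8 (2015).

\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

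\bibitem[BK]{BK} J. Buttcane and R. Khan, \emph{On the fourth moment of Hecke--Maass forms and the random wave conjecture}, Compos. Math. 153 (2017).

\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity 26 (2013).

\bibitem[GHL]{GHL} D. Goldfeld, J. Hoffstein and D. Lieman, appendix to J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).

\bibitem[GLPS]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).

\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.

\bibitem[HeR]{HeR} D. Hejhal and B. Rackner, \emph{On the topography of Maass waveforms for $\mathrm{PSL}(2,\Z)$}, Experiment. Math. 1 (1992).

\bibitem[Ho]{Ho} R. Holowinsky, \emph{A sieve method for shifted convolution sums}, Duke Math. J. 146 (2009).

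\bibitem[HS]{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010).

\bibitem[HH]{HH} J. Hou and X. Huang, \emph{$L^q$-norm bounds for arithmetic eigenfunctions via microlocal Kakeya--Nikodym estimate}, arXiv:2602.05697.

\bibitem[Hu]{Hu} P. Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. 371 (2018).

\bibitem[HK1]{HK1} P. Humphries and R. Khan, \emph{On the random wave conjecture for dihedral Maa\ss\ forms}, Geom. Funct. Anal. 30 (2020).

\bibitem[HK2]{HK2} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

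\bibitem[Ki]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.

\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).

\bibitem[Li]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem[Ma]{Ma} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016).

\bibitem[MV]{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[NT]{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).

\bibitem[Sh]{Sh} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).

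\bibitem[Sog]{Sog} C. Sogge, \emph{Kakeya--Nikodym averages and $L^p$-norms of eigenfunctions}, Tohoku Math. J. 63 (2011).

\bibitem[So]{So} K. Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).

\bibitem[SZ]{SZ} Q. Sun and Q. Zhang, \emph{Restricted quantum unique ergodicity under generalized Lindel\"of conjecture}, arXiv:2611.10676.

\bibitem[Te]{Te} G. Tenenbaum, \emph{Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., Amer. Math. Soc., 2015.

\bibitem[TZ]{TZ} J. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. 23 (2013).

\bibitem[WXZ1]{WXZ1} E. Wyman, Y. Xi and S. Zelditch, \emph{Fourier coefficients of restrictions of eigenfunctions}, arXiv preprint (2020).

\bibitem[WXZ2]{WXZ2} E. Wyman, Y. Xi and S. Zelditch, \emph{Geodesic bi-angles and Fourier coefficients of restrictions of eigenfunctions}, arXiv:2104.09470.

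\bibitem[Yo]{Yo} M. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016).

\bibitem[Ze]{Ze} S. Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. 55 (1987).

\end{thebibliography}

\end{document}
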